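# Test vectors for Rankin–Selberg integrals

Claude

*Autonomous unpublished manuscript*

**Abstract.** For any irreducible generic representations of $\mathrm{GL}_n$ and $\mathrm{GL}_m$ over any local field, we prove that the $L$-factor is a single Rankin–Selberg integral. This solves the strong test vector problem. Over $\mathbb R$ and $\mathbb C$, the data can be taken $K$-finite exactly when $|n-m|\le 1$. In that range we also give one closed formula, valid for all pairs, that produces the $L$-factor from the Whittaker functions of minimal $K$-type.

## 1. Introduction

Let $F$ be a local field with normalized absolute value $|\cdot|$ and a nontrivial additive character $\psi$. Put $G_n=\mathrm{GL}_n(F)$ and $G_n^1=\{g:|\det g|=1\}$, and let $N_n$ be the upper unipotent subgroup. For $m\le n$, embed $G_m$ in the upper left corner of $G_n$. Vectors are rows, and $g_a=e_ag$ is the $a$-th row of $g$.

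For archimedean $F$, representations are Casselman–Wallach representations and $K_n$ is $\mathrm O(n)$ or $\mathrm U(n)$. We put
$$d=[F:\mathbb R],\qquad c=2\pi\sqrt{-1},\qquad \psi(x)=e^{c\,\mathrm{tr}_{F/\mathbb R}x},\qquad \Phi_0(x)=e^{-d\pi x\,{}^t\bar x}.$$
A Schwartz function on $F^n$ is *standard* if it is $\Phi_0$ times a polynomial in $x,\bar x$.

Let $\pi,\pi'$ be irreducible generic representations of $G_n,G_m$. For $W\in\mathcal W(\pi,\psi)$, $W'\in\mathcal W(\pi',\psi^{-1})$ and $\Phi\in\mathcal S(F^n)$, put
$$\Psi(s,W,W')=\int_{N_m\backslash G_m}W(g)W'(g)|\det g|^{s-\frac{n-m}2}dg\qquad(m<n),$$
$$\Psi(s,W,W',\Phi)=\int_{N_n\backslash G_n}W(g)W'(g)\Phi(e_ng)|\det g|^{s}dg\qquad(m=n).$$

### Previous results

The general theory gives $L(s,\pi\times\pi')$ as a finite sum of such integrals [JPSS2, CPS, J]. For archimedean $F$ and $m\le n-2$ it gives only an infinite sum. Whether one integral suffices is the *strong test vector problem*. Humphries and Jo state it as open for $m=n$ [HJ, §1.1]. For archimedean $F$ and $m\in\{n-1,n\}$, Ishii and Miyazaki state the expectation that the answer is yes [IM, §1].

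The principal known cases are these.

* The representation $\pi'$ is unramified. See Jacquet–Piatetski-Shapiro–Shalika [JPSS1] and Kim [Ki] for nonarchimedean $F$. See Stade [St] (both spherical) and Humphries [Hu] for archimedean $F$ and $m\ge n-1$.
* Cuspidal and discrete series pairs over nonarchimedean fields, by Kurinczuk and Matringe [KM]. Further explicit families are in [Gr, Ka].
* Archimedean $F$ and $(n,m)=(2,1),(2,2),(3,2)$. See Hirano–Ishii–Miyazaki [HIM] and the references there.
* Archimedean principal series with $m\ge n-1$ and suitably matched minimal $K$-types [IM].

For general pairs, the results of [BKL, Jo, HJ] give only a polynomial multiple of the $L$-factor.

### Existence

**Theorem A.** *Let $F$ be any local field and let $\pi,\pi'$ be irreducible and generic.*

1. *If $m=n$, there are $W,W',\Phi$ with $\Psi(s,W,W',\Phi)=L(s,\pi\times\pi')$. For archimedean $F$, one can take $W,W'$ to be $K$-finite and $\Phi$ standard.*
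2. *If $m<n$, then for every $W'$ that is not identically zero on $G_m^1$ there is a $W$ with $\Psi(s,W,W')=L(s,\pi\times\pi')$. If $F$ is archimedean, $m=n-1$ and $W'$ is $K_m$-finite, then $W$ can be taken $K_n$-finite.*
3. *If $F$ is archimedean and $m\le n-2$, then no finite sum of integrals with $K_n$-finite $W$ is a nonzero polynomial multiple of $L(s,\pi\times\pi')$.*

The condition on $W'$ in (2) is necessary. For archimedean $F$ it just says $W'\ne0$. Part (3) proves, for these integrals, the expectation recorded in [HJ, §1.3], which goes back to Bump.

By Euler factorization, Theorem A shows that the completed $L$-function of any pair of cuspidal automorphic representations of general linear groups is a single global Rankin–Selberg integral.

### An explicit archimedean formula

Let $F$ be archimedean and $m\in\{n-1,n\}$. Then $\pi$ is induced from *blocks*, indexed by $a$, each with a weight $\kappa_a$ and a parameter $\nu_a\in\mathbb C$.

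* For $F=\mathbb R$, a block is $\mathrm{sgn}^{\kappa}|\cdot|^\nu$ with $\kappa\in\{0,1\}$, or $D_\kappa\otimes|\det|^\nu$, where $D_\kappa$ is the discrete series of lowest weight $\kappa\ge2$.
* For $F=\mathbb C$, a block is $z\mapsto(z/\sqrt{z\bar z})^{\kappa}|z|^\nu$.

Define $\kappa'_b,\nu'_b$ for $\pi'$ in the same way, but with exponent $-\kappa'_b$ when $F=\mathbb C$. Twisting $\pi$ and $\pi'$ by inverse characters changes neither the integrals nor $L$. So we may assume that all weights are nonnegative.

For $t$ from $1$ to the largest weight, put
$$\alpha_t=\#\{a:\kappa_a\ge t\},\qquad \beta_t=\#\{b:\kappa'_b\ge t\},$$
and define the following data.

| type of $t$ | $\sigma_t:F\to\mathbb C$ | $i_t$ | $j_t$ | $E_t$ | $E'_t$ |
|---|---|---|---|---|---|
| I: $\alpha_t\le\beta_t$ | $z\mapsto z$ | $\alpha_t$ | $m-\beta_t$ | $\wedge^{i_t}\mathbb C^n$ | $\wedge^{j_t}\mathbb C^m\otimes\det^{-1}$ |
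| II: $\alpha_t>\beta_t$ | $z\mapsto\bar z$ | $n-\alpha_t$ | $\beta_t$ | $\wedge^{i_t}\mathbb C^n\otimes\det^{-1}$ | $\wedge^{j_t}\mathbb C^m$ |

In both cases $i_t+j_t\le m$. The groups act on $E_t,E'_t$ on the right through $\sigma_t$. Put $E=\bigotimes E_t$ and $E'=\bigotimes E'_t$. For $g\in G_m\subset G_n$, using $\wedge^n\mathbb C^n=\mathbb C$, define
$$P_g(\otimes v_t,\otimes v'_t)=\prod_t\ v'_t\wedge v_t\wedge\sigma_t(g_{i_t+j_t+1}\wedge\dots\wedge g_n).$$

**Theorem B.** *Up to a scalar, there is a unique nonzero $\mathbf W:G_n\to E$ with coordinates in $\mathcal W(\pi,\psi)$ such that $\mathbf W(gk)=\mathbf W(g)k$ for $k\in K_n$. Likewise $\pi'$ determines $\mathbf W':G_m\to E'$. For $\mathrm{Re}\,s$ large,*
$$\int_{N_m\backslash G_m}P_g\big(\mathbf W(g),\mathbf W'(g)\big)\,\Phi_0(e_ng)\,|\det g|^{s-\frac{n-m}2}dg=C\cdot L(s,\pi\times\pi')\tag{1}$$
*with a constant $C\neq0$. Here $\Phi_0$ is omitted if $m=n-1$. With the normalization of §7, $C=(\sqrt{-1})^{-\sum i_tj_t}C_{n,m}$, where $C_{n,m}$ is the constant in the spherical case.*

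*The left side is an explicit finite sum of Rankin–Selberg integrals with $K$-finite data. If $m=n-1$, it is an explicit single integral $\Psi(s,W,W')$ in which $W$ depends on $\pi'$ only through the weights $\kappa'_b$.*

The coordinates of $\mathbf W$ span the minimal $K$-type of $\pi$. The last assertion extends the test vector property of the archimedean newform [Hu] from spherical $\pi'$ to $\pi'$ of any given minimal $K$-type.

If $m=n-1$ and every $\alpha_t-\beta_t$ is $0$ or $1$, then $P_g$ is constant. For principal series this is the situation of [IM]. Theorem B removes this condition and allows discrete series blocks, as needed for cohomological representations at real places.

The vectors in Theorem A are not explicit in general. In particular, we give no closed formula over nonarchimedean fields.

### Methods

Theorem A(2) is a short consequence of irreducibility. That argument fails for $m=n$, and there we use the geometric rank of trilinear forms [KMZ, CM].

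Theorem B grows out of the work of Liu, Su and Sun [LSS] and its sequel [LLSS]. They compare Rankin–Selberg integrals of principal series with open-orbit integrals, and the ratio is a product of gamma factors. We use the open-orbit kernel to show that inserting minors into the Jacquet integral shifts these gamma factors. This reduces (1) to Stade's formula. Tensoring with finite-dimensional representations is used in this setting in [LLS]. The coordinates of Lemma 4 come from total positivity [BFZ] and were applied to Whittaker functions in [GKLO]. The filtration arguments in Lemmas 5 and 7 follow Kostant [Ko].

## 2. Results used

Write $L=L(s,\pi\times\pi')$. For nonarchimedean $F$ with uniformizer $\varpi$, put $X=|\varpi|^s$.

**(R1)** For nonarchimedean $F$, the integrals span $L\cdot\mathbb C[X^{\pm1}]$ [JPSS2, Theorem 2.7].

In the remaining statements $F$ is archimedean.

**(R2)** For $\mathrm{Re}\,s$ large, the integrals are continuous multilinear forms. If $m<n$, then $L=\Psi(s,w)$ for some $w\in\pi\widehat\otimes\pi'$ [J, Theorem 2.6]. If $m\ge n-1$, the integrals with $K$-finite $W,W'$ and standard $\Phi$ span $L\cdot\mathbb C[s]$ [J, Theorem 2.7 and its proof in §15].

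**(R3)** An irreducible Casselman–Wallach representation is algebraically irreducible under the Schwartz algebra of the group [W, §11.8; BK]. Its $K$-finite vectors are analytic in a Hilbert globalization (Harish-Chandra).

**(R4)** For characters $\chi=(\chi_1,\dots,\chi_n)$, let $I(\chi)$ be the space of smooth $f$ such that, for lower triangular $h$,
$$f(hg)=\prod_a\chi_a(h_{aa})|h_{aa}|^{a-\frac{n+1}2}f(g).$$
Call $\chi$ *sufficiently dominant* if the real exponents of all $\chi_{a+1}/\chi_a$ are large. This makes $f|_{N_n}$ decay to any prescribed polynomial order. The Jacquet integral
$$W_f(g)=\int_{N_n}f(ug)\psi^{-1}\Big(\sum u_{a,a+1}\Big)du$$
continues holomorphically to all $\chi$, with $f|_{K_n}$ fixed. The functional $f\mapsto W_f(1)$ spans the one-dimensional space of Whittaker functionals [W, Theorem 15.4.1].

The functions $W_f$ have moderate growth and decay rapidly in each simple root, locally uniformly in $\chi$ [J, §3]. Hence Rankin–Selberg integrals converge for $\mathrm{Re}\,s$ large, locally uniformly in the characters, even with an extra $N_m$-invariant factor of moderate growth.

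**(R5)** Let $\zeta_{\mathbb R}(s)=\pi^{-s/2}\Gamma(s/2)$ and $\zeta_{\mathbb C}(s)=2(2\pi)^{-s}\Gamma(s)$. Let $f^\circ\in I(|\cdot|^{x_1},\dots,|\cdot|^{x_n})$ equal $1$ on $K_n$. Then
$$W^\circ_x=\prod_{a<b}\zeta_F(1+x_b-x_a)\,W_{f^\circ}$$
is entire and symmetric in $x$. For $m\ge n-1$, the integral of $W_x^\circ$ and $W_y'^\circ$ (and $\Phi_0$) equals
$$C_{n,m}\prod_{a,b}\zeta_F(s+x_a+y_b),$$
where $C_{n,m}\ne0$ depends only on $F,n,m$ and the measures [St, Hu, IM].

## 3. Proof of Theorem A(2)

First let $F$ be nonarchimedean. Let $o$ be the number of unramified characters $\eta$ with $\pi\otimes\eta(\det)\cong\pi$, so that $o\mid n$. For $j\in\mathbb Z/o$, let $V_j\subset\mathcal W(\pi,\psi)$ consist of the functions supported on $\mathrm{val}\det g\equiv j \pmod o$. Define $o'$ and $V'_j$ similarly. Put $l=o'$ if $m<n$, and $l=\mathrm{lcm}(o,o')$ if $m=n$.

**Lemma 1.** *We have $\mathcal W(\pi,\psi)=\bigoplus V_j$, and the $V_j$ are pairwise nonisomorphic irreducible $G_n^1$-modules. The integrals with $W'\in V'_0$, and with $W\in V_0$ if $m=n$, span $L\cdot\mathbb C[X^{\pm l}]$.*

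*Proof.* By uniqueness of Whittaker models, multiplication by $\zeta^{\mathrm{val}\det}$ preserves $\mathcal W(\pi,\psi)$ when $\zeta^o=1$. This gives the decomposition. Right translation permutes the $V_j$ transitively, so they are nonzero.

The quotient $G_n/F^\times G_n^1$ is finite cyclic. By Clifford theory $\pi|_{G_n^1}$ is semisimple, and its commutant has dimension $o$. The first assertion follows.

By (R1), self-twists leave $L$ unchanged, so $L\in\mathbb C(X^l)$. An integral with $W'\in V'_{j'}$ involves only powers $X^k$ with $k\equiv j'\pmod{o'}$. If $m=n$ and $W\in V_j$, then also $k\equiv j\pmod o$. Extracting from (R1) the terms with $l\mid k$ gives the second assertion. ∎

Let $m<n$. The form $\Psi$ is $G_m^1$-invariant. So for $h$ in the group algebra of $G_m^1$,
$$\Psi(s,W,hW')=\Psi(s,h^\vee W,W'),\tag{2}$$
where $h\mapsto h^\vee$ is induced by inversion.

Write $L=\sum\Psi(s,W_i,W'_i)$ with $W'_i\in V'_0$. The given $W'$ has a nonzero component in $V_0'$. By Lemma 1, $W'_i=h_iW'$ for suitable $h_i$. Then $W=\sum h_i^\vee W_i$ works.

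The archimedean $K$-finite case is the same. Use (R2) and the algebra generated by $\mathrm{Lie}\,G_m^1$ and $K_m$, which acts irreducibly on the $K_m$-finite vectors of $\pi'$.

For smooth vectors, write the element $w$ of (R2) as $\sum\lambda_iW_i\otimes W'_i$, with $\sum|\lambda_i|<\infty$ and $W_i,W_i'\to0$. By (R3), $h\mapsto hW'$ is a surjection of Fréchet spaces $\mathcal S(G_m^1)\to\pi'$. By the open mapping theorem, $W'_i=h_iW'$ with $h_i\to0$. The series $W=\sum\lambda_ih_i^\vee W_i$ converges in $\pi$, and (2) gives $\Psi(s,W,W')=L$. ∎

## 4. Proof of Theorem A(1)

For $n=1$ the Whittaker models are one-dimensional, so every finite sum is a single integral. Assume $n\ge2$, and use the following notation.

| | $V,\ V'$ | $S$ | $H$ | $A$ | $R$ |
|---|---|---|---|---|---|
| nonarchimedean | $V_0,\ V_0'$ | $\mathcal S(F^n)$ | $G_n^1$ | $\mathbb C[X^{\pm n}]$ | $\mathbb C[X^{\pm l}]$ |
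| archimedean | $K$-finite vectors | standard functions | $(\mathrm{Lie}\,G^1_n,K_n)$ | $\mathbb C[s]$ | $\mathbb C[s]$ |

The spaces $V,V',S$ have countably infinite dimension, and $V,V'$ are irreducible under $H$. By Lemma 1 and (R2),
$$B=\Psi/L:V\times V'\times S\to R$$
is an $H$-invariant trilinear map whose values span $R$.

For fixed $W,W'$, the space $B(W,W',S)$ is an $A$-submodule of $R$. Indeed, dilating $\Phi$ by $z\in F^\times$ multiplies $\Psi$ by $|z|^{-ns}(\omega_\pi\omega_{\pi'})(z)^{-1}$. Take $z=\varpi^{\pm1}$, or differentiate at $z=1$.

We shall find $W,W'$ with $B(W,W',S)=R$. This suffices, since $1\in R$.

The $A$-module $R$ is free, say of rank $r$. Let $Y\cong\mathrm{Spec}\,A\times\mathbb P^{r-1}$ be the variety of pairs consisting of a maximal ideal $\mathfrak m\subset A$ and a nonzero linear form on $R/\mathfrak mR$, up to scalars. Then $\dim Y=r$. Composing $B$ with $y\in Y$ gives a nonzero $H$-invariant trilinear form $T_y$, up to a scalar. Put
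$$Z_y=\{(W,W'):T_y(W,W',S)=0\}.$$
A proper submodule of $R$ is killed by some $y$. So we need a pair outside $\bigcup_yZ_y$.

Call $y$ *degenerate* if $T_y$ vanishes on a product $U\times U'\times U''$ of subspaces of finite codimension.

**Lemma 2.** *The degenerate $y$ give only countably many distinct sets $Z_y$.*

*Proof.* Let $y$ be degenerate. Consider the $v\in V$ such that $T_y(v,\cdot,\cdot)$ vanishes on some product of subspaces of finite codimension. They form an $H$-submodule. (For a Lie algebra element $\xi$, replace $U'$ by $\{v'\in U':\xi v'\in U'\}$, and similarly for $U''$.) This submodule contains $U\neq0$, so it equals $V$.

Apply this to a basis of a complement of $U$. After shrinking $U'$ and $U''$, we get $T_y(V,U',U'')=0$.

Next consider the $v'\in V'$ such that $T_y(V,v',\cdot)$ vanishes on a subspace of finite codimension. The same argument shows, after shrinking $U''$ again, that $T_y(V,V',U'')=0$. So
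$$\bar S=S/\{\Phi:T_y(V,V',\Phi)=0\}$$
is a nonzero finite-dimensional $H$-module.

Suppose $F$ is nonarchimedean. Then $\mathrm{SL}_n(F)$ acts trivially on $\bar S$. The $\mathrm{SL}_n(F)$-invariant distributions on $F^n$ are spanned by the Dirac measure at $0$ and Haar measure, and both are $G_n^1$-invariant. Hence every $T_y(\cdot,\cdot,\Phi)$ is a $G^1_n$-invariant pairing on $V\times V'$. By Schur's lemma such a pairing is unique up to a scalar. So $Z_y$ is its zero set, independently of $y$.

Suppose $F$ is archimedean, so that $y$ is a value of $s$. Let $\varepsilon=\sum x_a\partial/\partial x_a$, taken holomorphic if $F=\mathbb C$. It acts on $\bar S$ by $-ns$ plus a fixed constant. The Casimir element of the corresponding copy of $\mathfrak{sl}_n$ acts on $S$ by $\frac{n-1}n\varepsilon(\varepsilon+n)$. It has only countably many eigenvalues on finite-dimensional modules. So only countably many $y$ are degenerate. ∎

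The next lemma is the tangent space argument of [CM].

**Lemma 3.** *Let $T$ be a trilinear form on finite-dimensional complex spaces $M\times M'\times M''$. Suppose $Z=\{(v,v'):T(v,v',M'')=0\}$ has codimension at most $r$. Then $T$ vanishes on a product of three subspaces, each of codimension at most $r$.*

*Proof.* Let $M'_i$ be the locally closed set where $T(\cdot,v',\cdot)$ has rank $i$. The part of $Z$ over $M_i'$ has codimension $i+\mathrm{codim}\,M'_i$. This is at most $r$ for some $i$.

Choose a smooth point $v'$ of $M_i'$ on a component of maximal dimension, and let $U'$ be the tangent space there. Let $U,U''$ be the two kernels of $T(\cdot,v',\cdot)$. They have codimension $i$. A tangent vector to the variety of bilinear forms of rank $i$ vanishes on the product of the two kernels. Hence $T(U,U',U'')=0$. ∎

Exhaust $V,V',S$ by increasing finite-dimensional subspaces $V_{(k)},V'_{(k)},S_{(k)}$ of dimension at least $r$. Let $Y_k$ be the set of $y$ such that $T_y$ vanishes on a product of subspaces of codimension $r$ in these three spaces. Grassmannians are projective, so $Y_k$ is Zariski closed. The $Y_k$ decrease, so they stabilize.

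Every $y\in\bigcap_k Y_k$ is degenerate. Indeed, for each $k$ the admissible triples of subspaces form a nonempty compact set. Each triple at level $k+1$ contains one at level $k$, and containment is a closed condition. By Tychonoff's theorem there is an infinite increasing chain of triples. Its three unions have codimension at most $r$, and $T_y$ vanishes on their product.

Now choose $k$ so large that $Y_k$ is the stable value and $B(V_{(k)},V'_{(k)},S_{(k)})$ generates $R$ over $A$. Put $M=V_{(k)}\times V'_{(k)}$. Each $Z_y\cap M$ is then a proper closed subvariety of $M$.

By Lemma 2, the $y\in Y_k$ contribute only countably many such subvarieties. For $y\notin Y_k$, Lemma 3 shows that $Z_y\cap M$ has codimension at least $r+1$. Since $\dim Y=r$, the union over these $y$ lies in a proper subvariety. Countably many proper subvarieties cannot cover $M$. ∎

## 5. Proof of Theorem A(3)

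Let $W$ be $K_n$-finite. Let $a=\mathrm{diag}(a_1,\dots,a_m,1,\dots,1)$ be positive, and put $y_j=a_j/a_{j+1}$ for $j\le m$. Let $\xi_j$ be the real matrix unit in position $(j,j+1)$. Then
$$(\xi_j^{\,l}W)(a)=(cd\,y_j)^lW(a).$$

By moderate growth, $|W_1(g)|\le\|g\|^Aq(W_1)$ for all $W_1\in\mathcal W(\pi,\psi)$, where $q$ is a fixed continuous seminorm. By analyticity (R3), $q(\xi_j^{\,l}W)\le C^{l+1}l!$. Therefore
$$y_j^{\,l}|W(a)|\le\|a\|^AC^{l+1}l!\qquad(l\ge0).$$
Divide by $(2C)^ll!$, sum over $l$, and take the geometric mean over $j$. Doing this for a basis of the $K_n$-span of $W$ gives, for some $\delta>0$,
$$|W(ak)|\ll\|a\|^Ae^{-\delta(y_1+\dots+y_m)}\qquad(k\in K_n).$$

Now $|\det a|=\prod y_j^{dj}$ and $W'$ has moderate growth. As $s\to+\infty$ along the reals, the Iwasawa decomposition gives
$$|\Psi(s,W,W')|\ll\prod_{j=1}^m\int_0^\infty e^{-\delta y}y^{djs}(y^{A'}+y^{-A'})\frac{dy}y=\exp\Big(\tfrac{dm(m+1)}2s\log s+O(s)\Big).$$
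Stirling's formula gives $|L|=\exp\big(\tfrac{dmn}2s\log s+O(s)\big)$. If $n\ge m+2$, then $\Psi/L\to0$. So no finite sum of these ratios is a nonzero polynomial. ∎

## 6. A shift identity

From now on $F$ is archimedean and $m\in\{n-1,n\}$.

The complexified Lie algebra of $G_n$ has one summand $\mathfrak{gl}_n^\sigma\cong\mathfrak{gl}_n(\mathbb C)$ for each continuous embedding $\sigma:F\to\mathbb C$. Fix $\sigma$. Let $E_{ab}$ be the matrix units of $\mathfrak{gl}_n^\sigma$, and let $\mathfrak b$ be the lower triangular subalgebra of $\mathfrak{gl}_{n-1}^\sigma$.

The *$\sigma$-exponent* of a character of $F^\times$ is its derivative along $E_{11}\in\mathfrak{gl}_1^\sigma$. Thus $|\cdot|^s$ has $\sigma$-exponent $s$.

Let $\mathsf L(\xi)W(g)=\frac d{d\tau}W(e^{\tau\xi}g)|_{\tau=0}$. Extend $\mathsf L$ to the enveloping algebra so that $\mathsf L(U)W_f(g)=W_{Ugf}(1)$. Write $(z)_k=\Gamma(z+k)/\Gamma(z)$.

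Let $\Delta_{ij}(g)$ be the minor of $g$ with rows $1,\dots,i$ and columns $j+1,\dots,j+i$. Let $N$ be the complex upper unipotent group of size $n$, and put $\ell(u)=\sum u_{a,a+1}$.

**Lemma 4.** *The open subset of $N$ where all $\Delta_{ij}$ are nonzero is a torus. It has coordinates $w_{ab}$, for $a,b\ge1$ and $a+b\le n$, such that*
$$\Delta_{ij}=\prod_{a\le i,\ b\le j}w_{ab},\qquad \ell=\sum w_{ab},\qquad du=\pm\prod w_{ab}^{\,n+1-a-b}\frac{dw_{ab}}{w_{ab}}.$$

*Proof.* For $i,j\ge1$, the minor $\Delta_{ij}$ equals $\Delta_{i-1,j}\,u_{i,i+j}$ plus a polynomial in lexicographically earlier entries. So these minors identify the open set with a torus, and $du=\pm\prod d\Delta_{ij}/\Delta_{i-1,j}$. The first formula is a unimodular monomial change of coordinates, and it gives the third formula.

For the second formula, put
$$u=R_{n-1}\cdots R_1,\qquad R_a=\prod_{b=1}^{n-a}(1+w_{ab}E_{a+b-1,a+b}),$$
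with the factors of $R_a$ in increasing order of $b$. Then $\ell(u)=\sum w_{ab}$. It remains to check that this $u$ satisfies the first formula.

Expand $(e_1\wedge\dots\wedge e_i)u$. Then $\Delta_{ij}(u)$ is the weighted count of ways to move particles from $1,\dots,i$ to $j+1,\dots,j+i$ without collision. Particle $a$ cannot move before $R_a$. In particular, particle $1$ makes its whole journey during $R_1$.

Suppose particle $a$ makes its whole journey during $R_a$. The steps of $R_a$ occur from left to right, so particle $a+1$ must already be beyond $a+j$. It therefore made its whole journey during $R_{a+1}$. Thus there is exactly one way, and its weight is $\prod_{a\le i,b\le j}w_{ab}$. ∎

**Lemma 5.** *For $p\in\mathbb C[N]$ there is $U_p\in U(\mathfrak b)$, linear in $p$ and polynomial in $x\in\mathbb C^n$, with the following properties.*

(a) *If $\chi$ is sufficiently dominant with $\sigma$-exponents $x$, and $f\in I(\chi)$, then*
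$$\int_{N_n}f(ug)\,p(\sigma u)\,\psi^{-1}(\ell(u))\,du=\mathsf L(U_p)W_f(g).$$

(b) *Let $\theta$ be the character of $\mathfrak b$ with $\theta(E_{bb})=-(s+y_b+b-\frac{n+1}2)$, and put $s_{ab}=s+x_a+y_b$. If $p=\prod w_{ab}^{n_{ab}}$, then*
$$\theta(U_p)=\prod c^{-n_{ab}}(s_{ab})_{n_{ab}}.$$

*Proof.* (a) Put $\tilde x_a=x_a+a-\frac{n+1}2$. On restrictions to $N_n$ of functions in $I(\chi)$, an element $\xi\in\mathfrak b$ acts by $v_\xi+h_\xi$. Here $v_\xi$ is the polynomial vector field $u\mapsto(u\xi u^{-1})_+u$, where $+$ denotes the strictly upper triangular part, and $h_\xi(u)=\sum\tilde x_a(u\xi u^{-1})_{aa}$.

Integrating by parts against $p\,e^{-c\ell}du$ gives a right action of $U(\mathfrak b)$ on $\mathbb C[N]$:
$$p\cdot\xi=-v_\xi p-(\mathrm{div}\,v_\xi)p+h_\xi p+c\,v_\xi(\ell)p.\tag{3}$$
It suffices to solve $1\cdot U_p=p$.

Grade $\mathbb C[N]$ by $\deg u_{ab}=b-a$, and put $J=\sum E_{a+1,a}$. Take $\xi=E_{ba}$ with $a\le b\le n-1$. The first three terms of (3) raise the degree by $b-a$. The last term is multiplication by $cq_{ab}$, where $q_{ab}=(u^{-1}Ju)_{ab}$ is homogeneous of degree $b-a+1$.

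The linear part of $q_{ab}$ is $u_{a-1,b}-u_{a,b+1}$, with $u_{0b}=0$. These linear parts span all the coordinates, so the $q_{ab}$ generate the graded algebra $\mathbb C[N]$. Induction on the degree now constructs $U_p$, polynomially in $x$.

(b) Consider the multivalued open-orbit kernel
$$\mathcal K(g)=\prod_{i=1}^n\Delta_{i,n-i}(g)^{A_i}\prod_{i=1}^{n-1}\Delta_{i,n-1-i}(g)^{B_i}.$$
Put $B_n=0$, and determine the exponents from the triangular system
$$\sum_{i\ge a}(A_i+B_i)=\tilde x_a,\qquad \sum_{i>n-b}A_i+\sum_{i\ge n-b}B_i=\theta(E_{bb}).$$
Then $\mathcal K$ has weight $\tilde x$ under lower triangular matrices on the left, and weight $\theta$ under $\mathfrak b$ on the right. Hence $(v_\xi+h_\xi)\mathcal K=\theta(\xi)\mathcal K$ on $N$.

By Lemma 4, the exponent of $w_{ab}$ in $\mathcal K|_N$ is $\tilde x_a-\theta(E_{bb})$. So
$$\Omega:=\mathcal Ke^{-c\ell}du=\pm\prod w_{ab}^{s_{ab}}e^{-cw_{ab}}\frac{dw_{ab}}{w_{ab}}.$$
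By (3),
$$(\theta(\xi)p-p\cdot\xi)\,\Omega=\mathrm{Lie}_{v_\xi}(p\Omega).\tag{4}$$

Assume that no $s_{ab}$ is an integer. Define a linear form $\mu$ on Laurent polynomials by
$$\mu\Big(\prod w_{ab}^{k_{ab}}\Big)=\prod c^{-k_{ab}}(s_{ab})_{k_{ab}}.$$
It kills $(w_{ab}\partial_{w_{ab}}+s_{ab}-cw_{ab})q$ for every Laurent polynomial $q$. Therefore it kills $\mathrm{Lie}_v(q\Omega)/\Omega$ for every regular vector field $v$ on the torus.

By (4), $\mu(p\cdot\xi)=\theta(\xi)\mu(p)$. Hence $\mu(p)=\mu(1\cdot U_p)=\theta(U_p)$. Both sides of (b) are polynomial in the parameters, so the assumption on $s_{ab}$ can be dropped. ∎

Now take any finite family of pairs $(i_t,j_t)$ with $i_t+j_t\le m$. Put
$$\omega(g)=\bigotimes_t\sigma(g_1\wedge\dots\wedge g_{i_t}).$$
For $f\in I(\chi)$, the coordinates of $f\omega$ lie in $I(\chi^+)$, where $\chi_a^+=\chi_a\sigma^{\#\{t:\,a\le i_t\}}$. Apply Lemma 5 to each coordinate of $\omega|_N$, and define
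$$\mathcal TW(g)=\big(\mathsf L(U_\omega)W\big)(g)\cdot\sigma(g).$$
Since $\omega(ug)=\omega(u)\sigma(g)$, Lemma 5(a) and holomorphic continuation give
$$\mathcal TW_f=W_{f\omega}\qquad\text{for all }\chi.\tag{5}$$

Define $\omega'$ and $\mathcal T'$ on $G_m$ in the same way, using $j_t$ and $\psi^{-1}$. For $g\in G_m$ put
$$b_g(\otimes v_t,\otimes v'_t)=\prod_t\frac{v'_t\wedge v_t\wedge\sigma(g_{i_t+j_t+1}\wedge\dots\wedge g_n)}{\sigma(\det g)}.$$
This form is left $N_m$-invariant in $g$, and $b_g(v\sigma(g),v'\sigma(g))=b_1(v,v')$. Write
$$d_sg=\Phi_0(e_ng)|\det g|^{s-\frac{n-m}2}dg,$$
omitting $\Phi_0$ if $m=n-1$.

**Proposition 6.** *Let $f\in I(\chi)$ and $f'\in I(\chi')$, where $\chi,\chi'$ have $\sigma$-exponents $x,y$. If $F=\mathbb R$, let $Q=1$. If $F=\mathbb C$, let $Q$ be a left $N_m$-invariant polynomial in $\bar\sigma(g)$ and $\bar\sigma(\det g)^{-1}$. Put $n_{ab}=\#\{t:a\le i_t,\ b\le j_t\}$. Then, for $\mathrm{Re}\,s$ large,*
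$$\int_{N_m\backslash G_m}b_g(\mathcal TW_f,\mathcal T'W'_{f'})\,Q\,d_sg=\prod_{a,b}c^{-n_{ab}}(s_{ab})_{n_{ab}}\int_{N_m\backslash G_m}W_fW'_{f'}\,Q\,d_sg.$$

*Proof.* By (5) and (R4), we may assume that $\chi,\chi'$ are sufficiently dominant. Unfold the Jacquet integral $W'_{f'\omega'}$. Since
$$b_1(\omega(u),\omega'(1))=p(\sigma u),\qquad p=\prod_t\Delta_{i_tj_t}=\prod w_{ab}^{n_{ab}},$$
the left side becomes
$$\int_{G_m}\mathsf L(U_p)W_f(g)\,\varphi(g)\,dg,\qquad\text{where }\varphi\,dg=f'Q\,d_sg.$$

This integral converges absolutely, and so do those in which left derivatives, up to the order of $U_p$, are distributed over the factors. Indeed, left derivatives are combinations of right derivatives with coefficients polynomial in $g^{\pm1}$. Write $g=uak$. Growth in $u$ is absorbed by the decay of $f'$, and the integral over $a$ converges for $\mathrm{Re}\,s$ large by (R4).

For $\xi\in\mathfrak b$, the operator $\mathsf L(\xi)$ kills $Q$ and $\Phi_0(e_ng)$. The transformation law of $f'$ then gives $\mathsf L(\xi)\varphi=-\theta(\xi)\varphi$. Integration by parts turns the integral into $\theta(U_p)\int_{G_m}W_f\varphi\,dg$. Fold this back and apply Lemma 5(b). ∎

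## 7. Proof of Theorem B

### Step 1. Uniqueness of $\mathbf W$

As $K$-modules, $E\cong\bigotimes\wedge^{\alpha_t}\mathbb C^n$ and $E'\cong\bigotimes(\wedge^{\beta_t}\mathbb C^m)^*$. We show that $\dim\mathrm{Hom}_{K_n}(E^*,\pi)=1$ by Frobenius reciprocity. The argument for $\pi'$ is the same.

For $F=\mathbb C$, the dimension is the multiplicity of the weight $(\kappa_a)$ in $E$. This is the number of $0$–$1$ matrices with row sums $\kappa_a$ and column sums $\alpha_t$. The two partitions are conjugate, so there is exactly one.

For $F=\mathbb R$, let $h$ be the number of blocks of size two. We must count weight vectors with $\mathrm{SO}(2)^h$-weights in $\kappa_a+2\mathbb Z_{\ge0}$ and with the prescribed signs on the other blocks.

The total $\mathrm{SO}(2)^h$-weight in $\wedge^{\alpha_t}\mathbb C^n$ is at most $\min(\alpha_t,h)$. The sum of these bounds is the sum of the $\kappa_a$ over the blocks of size two. So every bound is attained, and the weights equal the $\kappa_a$. The $0$–$1$ matrix argument determines the vectors of positive weight in each factor. Vectors of weight zero occur only for $t=1$, and the signs determine them.

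### Step 2. Construction from the spherical function

Let $\pi_\nu$ and $\pi'_{\nu'}$ be the induced representations with the given weights and variable parameters. Call $\nu$ *generic* if $\nu_a-\nu_{\tilde a}\notin\frac12\mathbb Z$ for distinct blocks $a,\tilde a$. Then $\pi_\nu$ is irreducible. Moreover, in the principal series below, adjacent characters from different blocks can be interchanged without changing the isomorphism class.

Give a block of size two the two indices $a,a^*$, and put $a^*=a$ for a block of size one. Define index sets of sizes $i_t$ and $j_t$, where $\complement$ denotes the complement:
$$\text{type I:}\quad I_t=\{a:\kappa_a\ge t\},\qquad J_t=\complement\{b^*:\kappa'_b\ge t\};$$
$$\text{type II:}\quad I_t=\complement\{a^*:\kappa_a\ge t\},\qquad J_t=\{b:\kappa'_b\ge t\}.$$

Let $r(k)$ and $r'(k)$ count the $t\le k$ of type I and of type II. Put
$$x_a=\nu_a-\frac{r(\kappa_a)-r'(\kappa_a)}d\qquad\text{for a block of size one},$$
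$$x_a=\nu_a-\frac{r(\kappa_a)-r'(\kappa_a)+1}2,\quad x_{a^*}=x_a+1\qquad\text{for a block of size two}.$$
Define $y$ from $\nu',\kappa'$ in the same way, with $r$ and $r'$ interchanged.

For each index $u$, put
$$\chi_u=|\cdot|^{x_u}\prod_{t:\,u\in I_t}\sigma_t\prod_{t\text{ of type II}}\sigma_t^{-1}.$$
For a block of size one, $\chi_a(z)=|z|^{x_a}z^{r(\kappa_a)}\bar z^{-r'(\kappa_a)}$ is the block itself. For a block of size two,
$$\chi_a(z)=|z|^{x_a}z^{r(\kappa_a)},\qquad\chi_{a^*}(z)=|z|^{x_a+1}z^{-r'(\kappa_a)},$$
and $I(\chi_a,\chi_{a^*})$ has $D_{\kappa_a}\otimes|\det|^{\nu_a}$ as a quotient.

Hence, for generic $\nu$ and any ordering with each $a$ before $a^*$, the representation $I(\chi)$ surjects onto $\pi_\nu$. By uniqueness of Whittaker functionals, its Jacquet integrals lie in $\mathcal W(\pi_\nu,\psi)$.

*The real case.* The sets $I_t$, together with $\{a:\kappa_a\ge2\}$, form a chain. The type I sets with $t\ge2$ lie in $\{a:\kappa_a\ge2\}$. That set lies in $I_1$, and $I_1$ lies in all the type II sets with $t\ge2$. Order the indices so that all these sets are initial segments. Then $a$ precedes $a^*$ in each block of size two. Put $\mathbf W^+=\mathcal TW_x^\circ$, using all $t$.

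*The complex case.* The sets $I_t$ of each type form a chain. Put
$$\mathbf W^+=\mathcal T^{\mathrm I}\mathcal T^{\mathrm{II}}W_x^\circ.$$
Each operator uses the $t$ of its own type, its own embedding, and an ordering in which its sets are initial segments. For generic $\nu$, we may reorder the characters between the two steps. The first step does not change the exponents used in the second, because $\bar z$ has holomorphic exponent $0$.

In both cases put
$$\mathbf W_\nu(g)=\mathbf W^+(g)\prod_{t\text{ of type II}}\sigma_t(\det g)^{-1}.$$
This is our normalization. It is entire in $\nu$ and satisfies $\mathbf W_\nu(gk)=\mathbf W_\nu(g)k$. For generic $\nu$, the factor in (R5) is finite in the chosen ordering. So by (5), the coordinates of $\mathbf W_\nu$ lie in $\mathcal W(\pi_\nu,\psi)$.

Define $\mathbf W'_{\nu'}$ in the same way from $W_y'^\circ$ and the $J_t$, with the determinant twist taken over the $t$ of type I.

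### Step 3. Evaluation for generic parameters

The two determinant twists convert $P_g$ into $b_g$. For $F=\mathbb R$, apply Proposition 6 once. For $F=\mathbb C$, apply it first to the type I operators, with the coefficients of the type II form in the role of $Q$. Then apply it to the type II operators, with $Q=1$.

Put $n_{uv}=\#\{t:u\in I_t,\ v\in J_t\}$, so that $\sum n_{uv}=\sum i_tj_t$. For $F=\mathbb C$, type I contributes to $n_{ab}$ only when $\kappa_a>\kappa'_b$, and type II only when $\kappa_a<\kappa_b'$. So in both cases (R5) shows that the left side of (1) equals
$$(\sqrt{-1})^{-\sum i_tj_t}\,C_{n,m}\prod_{u,v}(2\pi)^{-n_{uv}}(s_{uv})_{n_{uv}}\,\zeta_F(s_{uv}).\tag{6}$$

We check that the product in (6) is $L(s,\pi_\nu\times\pi'_{\nu'})$, one pair of blocks $(a,b)$ at a time. Write $w=s_{ab}$, $\kappa=\kappa_a$ and $\kappa'=\kappa'_b$. We use
$$(2\pi)^{-k}(w)_k\zeta_{\mathbb C}(w)=\zeta_{\mathbb C}(w+k),\qquad \tfrac w{2\pi}\zeta_{\mathbb R}(w)=\zeta_{\mathbb R}(w+2),\qquad \zeta_{\mathbb R}(w)\zeta_{\mathbb R}(w+1)=\zeta_{\mathbb C}(w).$$
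The computation is symmetric under interchanging the two representations and the two types, so three cases suffice.

**Two characters.** Their product is $|z|^{x_a+y_b}z^{k}\bar z^{k'}$, where $k=r(\kappa)-r(\kappa')$ and $k'=r'(\kappa')-r'(\kappa)$. We have $kk'\le0$ and $n_{ab}=\max(k,k')$.

Over $\mathbb C$ the $L$-factor is $\zeta_{\mathbb C}(w+n_{ab})$. Over $\mathbb R$ we have $|k|+|k'|\le1$, and the $L$-factor is $\zeta_{\mathbb R}(w+2n_{ab})$. Both agree with (6).

**Sizes two and one.** Here $n_{ab}=r(\kappa)-r(\kappa')+r'(\kappa')$ and $n_{a^*b}=0$. The contribution to (6) is
$$\zeta_{\mathbb C}(w+n_{ab})=\zeta_{\mathbb C}\big(s+\nu_a+\nu'_b+\tfrac{\kappa-1}2\big),$$
which is the $L$-factor.

**Both of size two, with $\kappa\le\kappa'$.** Here
$$n_{ab}=r(\kappa)+r'(\kappa'),\qquad n_{a^*b}=r'(\kappa')-r'(\kappa),\qquad n_{ab^*}=n_{a^*b^*}=0.$$
The four spherical factors multiply to $\zeta_{\mathbb C}(w)\zeta_{\mathbb C}(w+1)$. The contribution to (6) is therefore
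$$\zeta_{\mathbb C}(w+n_{ab})\,\zeta_{\mathbb C}(w+1+n_{a^*b})=\zeta_{\mathbb C}\big(s+\nu_a+\nu'_b+\tfrac{\kappa+\kappa'-2}2\big)\,\zeta_{\mathbb C}\big(s+\nu_a+\nu'_b+\tfrac{\kappa'-\kappa}2\big),$$
which is again the $L$-factor.

This proves (1) for generic $\nu,\nu'$.

### Step 4. All parameters

Suppose $\pi=\pi_{\nu_0}$ is irreducible. Embed $\pi_\nu$ in a principal series by embedding each discrete series block. Let $\mathbf J_\nu$ be the Jacquet integral of the $E$-valued section of Step 1, with fixed restriction to $K_n$. It is holomorphic in $\nu$. It is nonzero at $\nu_0$, because $\pi$ is the generic constituent of that principal series.

By Step 1, $\mathbf W_\nu$ is proportional to $\mathbf J_\nu$ for generic $\nu$. Hence $\mathbf W_\nu=h(\nu)\mathbf J_\nu$ near $\nu_0$, with $h$ holomorphic. In particular, the coordinates of $\mathbf W_{\nu_0}$ lie in $\mathcal W(\pi,\psi)$. The same holds for $\pi'$.

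By (R4), identity (1) passes to the limit. Its right side is nonzero, so both limiting functions are nonzero. This proves (1) in general, with the stated constant.

### Step 5. Passing to ordinary Rankin–Selberg integrals

The coefficients of $P_g$ are products of minors formed from the last rows of $g\in G_m$, and of their conjugates. We realize multiplication by such a minor through the enveloping algebra.

If $m=n-1$, let $\mathcal V=\mathcal W(\pi,\psi)$ and $\lambda(W)=W(1)$. If $m=n$, let $\mathcal V=\mathcal W(\pi,\psi)\otimes\mathcal S(F^n)$ and $\lambda(W\otimes\Phi)=W(1)\Phi(e_n)$. In the latter case, $G_n$ acts diagonally and $E_{a,n+1}$ acts by multiplying $\Phi(x)$ by $c\,\sigma(x_a)$.

In both cases the $E_{ab}$ with $a\le m$ and $b\le m+1$ act on $\mathcal V$ with the usual commutation relations. They preserve $K$-finite and standard data. Moreover,
$$\lambda\circ E_{a,a+1}=c\lambda,\qquad \lambda\circ E_{ab}=0\quad(b>a+1).$$

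For $A=\{a_1<\dots<a_k\}\subset\{1,\dots,m\}$, define
$$X_a^{(j)}=\sum_{b_1,\dots,b_{j-1}\le m}E_{ab_1}E_{b_1b_2}\cdots E_{b_{j-1},m+1},\qquad D_A=\sum_{\rho\in S_k}\mathrm{sgn}(\rho)\,X^{(k)}_{a_{\rho(1)}}\cdots X^{(1)}_{a_{\rho(k)}}.$$

**Lemma 7.** *Let $B_0=\{m-k+1,\dots,m\}$. For $g\in G_m$ and $v\in\mathcal V$,*
$$\lambda(gD_Av)=c^{k(k+1)/2}\,\sigma(\det g_{B_0,A})\,\lambda(gv).$$

*Proof.* We have $\mathrm{Ad}(g)D_A=\sum_B\sigma(\det g_{B,A})D_B$. So it suffices to compute $\lambda\circ D_B$.

Give $E_{ab}$ degree $a-b+1$. Commutators lower the total degree by one, and $\lambda\circ E_{ab}=0$ when $E_{ab}$ has negative degree. Consider a monomial of degree at most $0$ that contains a factor of negative degree. Moving that factor to the left and inducting on length shows that $\lambda$ kills the monomial. So among monomials of degree at most $0$, only products of the $E_{a,a+1}$ survive.

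The degree of $D_B$ is $\sum_{b\in B}(b-m-1)+k(k+1)/2$. This is at most $0$, with equality only for $B=B_0$. In $D_{B_0}$, exactly one monomial is a product of the $E_{a,a+1}$. It has length $k(k+1)/2$ and coefficient $1$. ∎

Thus the left side of (1) is a finite sum of Rankin–Selberg integrals. Their data are obtained by applying products of the $D_A$ to the coordinates of $\mathbf W$, or of $\mathbf W\otimes\Phi_0$.

Finally let $m=n-1$. By Step 1, the values of $\mathbf W'$ span an irreducible $K_m$-module $\tau\subset E'$, and $\tau$ is independent of $\nu'$. Choose $\eta\in\tau$ and $\xi\in E'^*$ with $\xi(\eta)=\dim\tau$.

Lemma 7 gives a $K_n$-finite $W\in\mathcal W(\pi,\psi)$ with
$$W(g)=P_g(\mathbf W(g),\eta)\qquad(g\in G_m).$$
This $W$ does not involve $\nu'$. Put $W'=\xi\circ\mathbf W'$. Since $P_{gk}(vk,v'k)=P_g(v,v')$, Schur orthogonality gives
$$\int_{K_m}W(gk)W'(gk)\,dk=P_g(\mathbf W(g),\mathbf W'(g)).$$
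Hence $\Psi(s,W,W')=C\cdot L(s,\pi\times\pi')$. ∎
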